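# The exact threshold for assortative and disassortative partitions of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when the vertices of a random $d$-regular graph can be split into two groups so that every vertex has at most $k$ neighbors in the other group (the assortative problem), or at most $k$ neighbors in its own group (the disassortative problem). For every sufficiently large fixed $d$, we prove a zero-one law with an explicit integer threshold and no undecided value of $k$. The threshold is the same for both problems, whether or not the groups must have equal size. This confirms, for large degrees, the threshold predicted by Behrens, Arpino, Kivva and Zdeborová with the cavity method. The proof is not computer-assisted.

## I. Introduction

Many problems on networks ask for a division of the nodes into two groups in which *each* node has few neighbors in the wrong group. If neighbors should agree, such divisions are called assortative, friendly or internal partitions. If neighbors should disagree, they are called disassortative partitions or defective 2-colorings. In statistical physics they are the metastable states of an Ising model.

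The classical requirement is that at most half of the neighbors of a vertex be misplaced. Ferber et al. [5] showed that $\mathbb G(n;1/2)$ has a bisection which is friendly at all but $o(n)$ vertices. Linial and Louis [8] found internal partitions in random regular graphs of even degree. Treves and Amit [15] had predicted, in a related dense model, that one can beat one half by a margin proportional to the square root of the degree.

Behrens, Arpino, Kivva and Zdeborová [1] made a much more precise prediction for random $d$-regular graphs. Using the non-rigorous cavity method, they computed the exact integer at which assortative bisections cease to exist. They argued that the disassortative problem has the same threshold, and conjectured that unbalanced partitions do no better.

The closest rigorous results concern binomial random graphs, and locate the margin to first order. Dandi, Gamarnik and Zdeborová [4] allow a small fraction of the vertices to violate the constraint. Minzer, Sah and Sawhney [9] satisfy every vertex of $\mathbb G(n;1/2)$, and record the sparse regular case as a conjecture of [1]. Both papers rely on inequalities checked by computer.

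In this paper we prove the exact threshold predicted in [1] for all sufficiently large $d$. The result covers both problems and partitions of all sizes, and it allows no exceptional vertices.

Section II defines the model. The results are stated in Section III and discussed in Section IV. Section V reduces the main theorem to three propositions, which are proved in Sections VI–X. A Gaussian inequality is proved in the Appendix.

We use the following conventions. An event holds *a.a.s.* if its probability tends to one as $n\to\infty$ with $d$ fixed and $dn$ even. Constants in statements about $n\to\infty$ may depend on $d$. Logarithms are natural, and $H$ is Shannon entropy. We write $\varphi$ and $\Phi$ for the standard normal density and distribution function. The joint distribution function of two standard normal variables with correlation $q$ is $\Phi_q$. It is log-concave on $\mathbb R^2$ by Prékopa's theorem [12].

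## II. The model

Let $\mathbb G_d(n)$ be a uniformly random simple $d$-regular graph on $\{1,\dots,n\}$. A *partition* is a non-constant map $\sigma:\{1,\dots,n\}\to\{\pm1\}$. It is a *bisection* if the sizes of its two classes differ by at most one.

Fix a sign $\eta\in\{\pm1\}$. An edge $uv$ is *frustrated* if $\eta\sigma_u\sigma_v=-1$. A partition is *$k$-stable* if every vertex meets at most $k$ frustrated edges. Thus $\eta=1$ gives the assortative problem and $\eta=-1$ the disassortative problem.

All computations take place in the pairing model, where each vertex has $d$ half-edges and the $dn$ half-edges are matched uniformly at random. A loop counts twice at its vertex. The resulting multigraph is simple with probability bounded away from zero, and is then distributed as $\mathbb G_d(n)$ [3]. Hence a.a.s. statements pass to $\mathbb G_d(n)$.

## III. The results

For $d\ge3$ and $0\le k\le d$, set

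$$
\Sigma(d,k):=\max_{0\le p\le1}\ \log\Big(2^{1-d/2}\sum_{j=0}^k\binom dj p^{j/2}(1-p)^{(d-j)/2}\Big). \tag{1}
$$

This quantity is non-decreasing in $k$, negative at $k=0$, and positive at $k=d$. The threshold is

$$
k_d:=\min\{k:\ \Sigma(d,k)>0\}.
$$

### A. Existence of stable partitions

**Theorem III.1.** *There is a constant $d_0$ such that, for every $d\ge d_0$, every $k$ and both signs $\eta$,*

$$
\begin{aligned}
&\lim_{n\to\infty}\mathbb P[\mathbb G_d(n)\text{ has a $k$-stable partition}]\\
&\quad=\lim_{n\to\infty}\mathbb P[\mathbb G_d(n)\text{ has a $k$-stable bisection}]
=\begin{cases}0&\text{if }k<k_d,\\ 1&\text{if }k\ge k_d.\end{cases}
\end{aligned}
$$

*For $k=k_d$, the numbers of $k$-stable partitions and of $k$-stable bisections are both a.a.s. $\exp(n\Sigma(d,k_d)+O(\log n))$.*

The *local resilience* of a graph with respect to a property is the least maximum degree of a subgraph whose edges can be deleted to destroy the property. The two signs in Theorem III.1 give the following.

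**Corollary III.2.** *For $d\ge d_0$, a.a.s. the local resilience of $\mathbb G_d(n)$ is exactly $k_d$, both with respect to connectivity and with respect to being non-bipartite.*

### B. Location of the threshold

The function

$$
s(h):=\log2+\max_{x\in\mathbb R}\big(-x^2/2+\log\Phi(x-h)\big)
$$

is strictly decreasing. Let $h_\star\approx0.351$ be its zero.

**Proposition III.3.** *As $d\to\infty$, we have $k_d=\frac d2-\big(\frac{h_\star}2+o(1)\big)\sqrt d$.*

Let $x_\star$ be the maximizer in $s(h_\star)$, and put $u:=x_\star-h_\star$. Then

$$
x_\star=\varphi(u)/\Phi(u),\qquad \log(2\Phi(u))=x_\star^2/2. \tag{2}
$$

The increasing function $\log(2\Phi)-\frac12(\varphi/\Phi)^2$ is about $-0.0003$ at $0.278$ and about $0.0007$ at $0.279$. It follows that

$$
\begin{gathered}
0.278<u<0.279,\qquad 0.609<\Phi(u)<0.610,\\
0.395<x_\star^2<0.397,\qquad 0.174<ux_\star<0.176.
\end{gathered}\tag{3}
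$$

## IV. Discussion and comments

### A. Comparing with the cavity prediction

The quantity (1) is the annealed, or replica symmetric, entropy at zero magnetization. In the notation of [1], Theorem III.1 says that the largest achievable assortativity is $d-k_d$. For example, $\Sigma(6,2)<0<\Sigma(8,3)$ matches the first transition for even degrees in [1, Table 1].

We do not compute $d_0$, so the prediction for small degrees is not settled here. The predicted number of partitions is established only at $k=k_d$.

### B. Comparing with earlier rigorous results

The constant $h_\star$ is the one found in [1], [4], [9], [15]. The theorems of [4] and [9] leave a window whose width is a small multiple of the square root of the degree. Theorem III.1 leaves no window, and it applies to graphs of bounded degree. For connectivity, Corollary III.2 sharpens the estimate $(1+o(1))d/2$ of Ben-Shimon, Krivelevich and Sudakov [2] to a single integer.

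### C. The methods

Moment computations for locally optimal cuts, and the use of log-concavity in them, go back to Gamarnik and Li [6]. The Gaussian variational problem in Section IX appears in [4], [9], and we reduce it by symmetry as in [9]. Those papers check the resulting inequality by computer, while the Appendix proves the case we need directly.

We also use the small subgraph conditioning method of Robinson and Wormald [14], in Janson's form [7]. Determinant formulas related to the one in Section X were obtained by Mori and Tanaka [10].

An exact threshold needs two further ingredients. First, $\Sigma(d,k_d)$ tends to zero with $d$, so the second moment exponent must be found without any error term. Second, the borderline case $\Sigma(d,k)=0$ must be excluded, which we do by an arithmetic argument.

## V. A proof of Theorem III.1

The theorem follows from three propositions. Each holds for all sufficiently large $d$ and both signs $\eta$.

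**Proposition V.1.** *For $k\in\{k_d-1,k_d\}$, the expected number of $k$-stable partitions is at most $n^{O(1)}e^{n\Sigma(d,k)}+o(1)$.*

**Proposition V.2.** *We have $\Sigma(d,k_d-1)<0$.*

**Proposition V.3.** *A.a.s. there are at least $n^{-2}e^{n\Sigma(d,k_d)}$ bisections which are $k_d$-stable.*

Propositions V.1 and V.2 and Markov's inequality give the zero-law at $k=k_d-1$. Proposition V.3 gives the one-law at $k=k_d$. A $k$-stable partition is also $(k+1)$-stable, so the other values of $k$ follow. The counting statement follows from Propositions V.1 and V.3. ∎

## VI. Preparatory results

### A. Counting colorings

We treat single maps $\sigma$ and ordered pairs of them together, as colorings with colors in a set $\Omega$.

- For a single map, $\Omega=\{\pm1\}$ and $\mathcal S_i:=\{(j_1,\dots,j_d)\in\Omega^d:\ \sum_\ell\eta\, i j_\ell\ge d-2k\}$.
- For a pair, $\Omega=\{\pm1\}^2$, and for $i=(i^1,i^2)$ we put $\mathcal S_i:=\mathcal S_{i^1}\times\mathcal S_{i^2}\subseteq\Omega^d$.

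A *star* is a tuple $(i;j_1,\dots,j_d)$ with $(j_1,\dots,j_d)\in\mathcal S_i$. Its $\ell$-th half-edge has *label* $(i,j_\ell)$. A coloring of a pairing is *valid* if, at each vertex, the color of the vertex and the colors of its neighbors form a star.

The *type* $N=(N_{ij})$ of a coloring counts the half-edges with each label. It is symmetric, has an even diagonal and has row sums divisible by $d$. Let $Z_N$ be the number of valid colorings of type $N$. Let $A(N)$ be the number of ways to assign a star to each vertex so that the label counts are $N$.

Let $P$ be a symmetric probability distribution on $\Omega^2$. Write $\alpha$ for its marginal and $P(j|i):=P_{ij}/\alpha_i$. Define

$$
W_i:=\sum_{\mathcal S_i}\prod_{\ell=1}^d\sqrt{P(j_\ell|i)\,\alpha_{j_\ell}},\qquad
U(P):=H(\alpha)+\sum_{i:\,\alpha_i>0}\alpha_i\log W_i .
$$

Let $m_h(N)$ be the probability that $dn$ independent labels with law $P$ have counts $N$. Let $m_e(N)$ be the probability that $dn/2$ independent labels with law $P$, together with their reversals, have counts $N$.

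**Lemma VI.1.** *If $P$ is positive on the support of $N$, then*

$$
\mathbb E Z_N=A(N)\prod_{i,j}P_{ij}^{N_{ij}/2}\cdot\frac{m_e(N)}{m_h(N)}. \tag{4}
$$

*Consequently,*

$$
\mathbb EZ_N\le(dn+1)^{|\Omega|^2}e^{nU(N/(dn))}. \tag{5}
$$

**Proof.** An assignment of stars with counts $N$ is compatible with exactly $\prod_i(N_{ii}-1)!!\prod_{i<j}N_{ij}!$ of the $(dn-1)!!$ pairings. Writing out the two multinomial probabilities gives (4).

Now take $P=N/(dn)$. Then $N$ is a most likely outcome under $m_h$, so $m_h(N)\ge(dn+1)^{-|\Omega|^2}$. Since $N$ is symmetric, the product in (4) is unchanged when $P_{ij}$ is replaced by $P_{ij}\alpha_j/\alpha_i$. There are at most $e^{nH(\alpha)}$ choices for the vertex colors. Summing the modified product over all stars with these central colors gives $\prod_iW_i^{\alpha_in}$, and (5) follows. ∎

Put $\beta_i:=\sum_j\sqrt{P(j|i)\alpha_j}$ and $Q_i(j):=\sqrt{P(j|i)\alpha_j}/\beta_i$. The definition of $W_i$ and the Cauchy–Schwarz inequality give

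$$
W_i=\beta_i^d\,Q_i^{\otimes d}(\mathcal S_i),\qquad W_i^2\le\alpha^{\otimes d}(\mathcal S_i)\le1. \tag{6}
$$

When $\alpha$ is positive, we can write

$$
P_{ij}=\alpha_i\alpha_j\big(1+2M_{ij}/\sqrt d\big)
$$

with $M$ symmetric and $M\alpha=0$. Since

$$
1-\beta_i=\tfrac12\sum_j\Big(\sqrt{P(j|i)}-\sqrt{\alpha_j}\Big)^2\ge\tfrac18\sum_j\big(P(j|i)-\alpha_j\big)^2,
$$

we get the following bound, uniformly in $d$ and $k$:

$$
U(P)\le\log|\Omega|-\tfrac12\sum_{i,j}\alpha_i\alpha_j^2M_{ij}^2. \tag{7}
$$

### B. The limit of large degree

For a single map, use the coordinates $(x,y)$ given by

$$
\alpha_i=\tfrac12\big(1+iy/\sqrt d\big),\qquad M_{ij}=\eta x\big(i-y/\sqrt d\big)\big(j-y/\sqrt d\big),
$$

and write $U_d(x,y)$ for $U(P)$. When $y=0$, a label is frustrated with probability $p=\frac12-x/\sqrt d$, and $U_d(x,0)$ is the logarithm in (1). Hence

$$
\Sigma(d,k)=\max_xU_d(x,0). \tag{8}
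$$

For a pair, call $P$ *balanced* if $\alpha_i=(1+qi^1i^2)/4$ for some $q\in[-1,1]$. Set $a:=(1+q)/2$ and $b:=(1-q)/2$. For $|q|<1$, the functions

$$
e_1(i)=\frac{i^1+i^2}{2\sqrt a},\qquad e_2(i)=\frac{i^1-i^2}{2\sqrt b},\qquad e_3(i)=\frac{i^1i^2-q}{\sqrt{1-q^2}}
$$

form an orthonormal basis of the mean-zero functions in $L^2(\alpha)$. Thus $M_{ij}=\eta\sum_{r,r'}X_{rr'}e_r(i)e_{r'}(j)$ for a symmetric $3\times3$ matrix $X$. Write $U_d(q,X)$ for $U(P)$, and put

$$
\mu_i^t:=\eta\, i^t\sum_j\alpha_jM_{ij}\,j^t,\qquad t=1,2.
$$

These quantities are linear in $X$. We write $\|X\|$ for the Frobenius norm.

**Lemma VI.2.** *Let $d\to\infty$ with $(d-2k)/\sqrt d\to h$. Then $U_d(x,y)$ and $U_d(q,X)$ converge, respectively, to*

$$
\begin{aligned}
G_1(x,y)&:=\log2-\tfrac12x^2+\tfrac12\log\Phi(x-h+y)+\tfrac12\log\Phi(x-h-y),\\
G_2(q,X)&:=H(\alpha)-\tfrac12\|X\|^2+\sum_i\alpha_i\log\Phi_{qi^1i^2}(\mu_i^1-h,\ \mu_i^2-h).
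\end{aligned}
$$

*The convergence holds with all derivatives, uniformly on compact sets (with $|q|<1$).*

**Proof.** We treat pairs, the other case being the one-dimensional version of the same argument. Put $\epsilon=d^{-1/2}$. Both $\beta_i$ and $Q_i$ are smooth functions of $(q,X,\epsilon)$ near $\epsilon=0$, with

$$
\beta_i=1-\tfrac{\epsilon^2}2\sum_j\alpha_jM_{ij}^2+O(\epsilon^3),\qquad Q_i(j)=\alpha_j\big(1+\epsilon M_{ij}+O(\epsilon^2)\big).
$$

So $d\log\beta_i$ converges with all derivatives. Pointwise convergence of $U_d$ follows from (6) and the central limit theorem. By the Arzelà–Ascoli theorem, it remains to bound each derivative of $F:=Q_i^{\otimes d}(\mathcal S_i)$ uniformly in $d$.

Under $Q_i$, the two frustration indicators of a half-edge have generating function

$$
g(z,w)=1+p_1(z-1)+p_2(w-1)+p_3(z-1)(w-1).
$$

The probability $F$ is the sum of the coefficients of $z^mw^{m'}$ in $g^d$ over $m,m'\le k$. The functions $\sqrt d(p_1-\frac12)$, $\sqrt d(p_2-\frac12)$ and $p_3$ have bounded derivatives in $(q,X)$. It therefore suffices to show that

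$$
\partial_{p_1}^{r_1}\partial_{p_2}^{r_2}\partial_{p_3}^{r_3}F=O\big(d^{(r_1+r_2)/2}\big). \tag{9}
$$

With $r=r_1+r_2+r_3\ge1$, differentiation replaces $g^d$ by

$$
O(d^r)\,(z-1)^{r_1+r_3}(w-1)^{r_2+r_3}g^{d-r}.
$$

Suppose that both $r_1+r_3$ and $r_2+r_3$ are positive. The sums over $m$ and $m'$ telescope, removing one factor $z-1$ and one factor $w-1$ and leaving a single coefficient. The four atoms of $Q_i$ are bounded below, so

$$
|g(e^{\mathrm i\theta},e^{\mathrm i\theta'})|\le e^{-c(\theta^2+\theta'^2)}\quad\text{on }[-\pi,\pi]^2
$$

for some $c>0$. Fourier inversion bounds the coefficient by $O(d^{-(r_1+r_2+2r_3)/2})$, which gives (9).

If $r_2+r_3=0$, condition on the second indicators. The first indicators are then independent, with means bounded away from $0$ and $1$. The same argument in one variable gives (9). The case $r_1+r_3=0$ is symmetric. ∎

## VII. Proofs of Propositions III.3 and V.1

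### A. Locating $k_d$

By (7), (8) and Lemma VI.2, we have $\Sigma(d,k)\to s(h)$ whenever $(d-2k)/\sqrt d\to h$. Since $\Sigma$ is monotone in $k$ and $s$ is strictly decreasing, Proposition III.3 follows. ∎

From now on $k\in\{k_d-1,k_d\}$, $h=h_\star$ and $\Sigma=\Sigma(d,k)$. The same argument shows that, as $d\to\infty$, we have $\Sigma\to0$ and $x_d\to x_\star$, where $x_d$ is any maximizer in (8). In particular, the maximum in (1) is attained at an interior point.

### B. The first moment

We bound $U$ on every type of partition.

Suppose first that $|y|\le20$. By (7), there is an absolute constant $x_0$ such that $U_d(x,y)\le-1\le\Sigma$ for $|x|>x_0$. The Hessian of $G_1$ is negative definite because $(\log\Phi)''<0$. By Lemma VI.2, $U_d$ is concave on $[-x_0,x_0]\times[-20,20]$ for large $d$. Exchanging the two colors shows that it is even in $y$. Hence $U_d(x,y)\le U_d(x,0)\le\Sigma$ on this rectangle.

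Now suppose that $|y|>20$, and let $\gamma\ge1/n$ be the density of the smaller class. If $\eta=1$, each vertex of the smaller class has at least $d/2$ neighbors in the smaller class. If $\eta=-1$, each vertex of the larger class does. Put

$$
L:=-\log\big(4\gamma(1-\gamma)\big)\ge y^2/d.
$$

Chernoff's bound gives $\mathbb P[\mathrm{Bin}(d,\gamma)\ge d/2]\le e^{-dL/2}$. By (6),

$$
U\le\gamma\big(\log(e/\gamma)-dL/4\big).
$$

We have $\log(e/\gamma)\le L+3$. For $d\ge100$ we also have $dL/4\ge dL/8+50\ge12(L+3)$. Therefore

$$
nU\le-11\,n\gamma\log(e/\gamma)\le-11\log n.
$$

There are at most $(dn+1)^2$ types. Summing (5) over them proves Proposition V.1. ∎

## VIII. A proof of Proposition V.2

Let $k=k_d-1$, so that $\Sigma\le0$, and suppose that $\Sigma=0$. Let $p$ attain the maximum in (1), and put

$$
\lambda:=\sqrt{\frac p{1-p}},\qquad F(z):=\sum_{j\le k}\binom djz^j,\qquad R(z):=F(z)^2-2^{d-2}(1+z^2)^d.
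$$

The maximum is zero and is attained in the interior, so $R(\lambda)=R'(\lambda)=0$. This implies $(1+\lambda^2)F'(\lambda)=d\lambda F(\lambda)$. Combining it with the identity $(1+z)F'(z)=dF(z)-d\binom{d-1}kz^k$, we obtain

$$
(1-\lambda)F(\lambda)=\binom{d-1}k\lambda^k(1+\lambda^2). \tag{10}
$$

Let $r$ be a prime with $d-k\le r\le d-1$. Since $k<d/2$, the prime $r$ is odd, exceeds $k$, and divides $\binom{d-1}k$. Extend the $r$-adic valuation to a valuation $v$ on the number field $\mathbb Q(\lambda)$, with $v(r)=1$. The leading coefficient of $R\in\mathbb Z[z]$ is $-2^{d-2}$, so $v(\lambda)\ge0$.

Modulo $r$ we have $(1+z)^d\equiv(1+z^r)(1+z)^{d-r}$. Since $d-r\le k<r$, truncation at degree $k$ gives

$$
F(z)\equiv(1+z)^{d-r}\pmod r. \tag{11}
$$

If $v(F(\lambda))>0$, then $\lambda=-1$ in the residue field. The equation $R(\lambda)=0$ would then give $2^{2d-2}=0$ in that field, which is impossible. Hence $v(F(\lambda))=0$, and (10) gives $v(1-\lambda)\ge1$.

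Expanding $R$ about its double root $\lambda$ now shows that $r^2$ divides the integer

$$
R(1)=\big(F(1)-2^{d-1}\big)\big(F(1)+2^{d-1}\big).
$$

By (11) and Fermat's little theorem, the second factor is congruent to $2^d$ modulo $r$. So $r^2$ divides $2^{d-1}-F(1)$.

This last integer lies strictly between $0$ and $2^{d-1}$, because $k<(d-1)/2$. On the other hand, by the prime number theorem and Proposition III.3,

$$
\prod_{\substack{d-k\le r\le d-1\\ r\text{ prime}}}r^2=e^{2k+o(d)}=e^{d+o(d)}>2^d
$$

for large $d$. This is a contradiction. ∎

## IX. A proof of Proposition V.3 (Part I)

In this section and the next, $k=k_d$, so that $\Sigma>0$. Let $P^\star$ be the distribution with coordinates $(x_d,0)$, and put $p=\frac12-x_d/\sqrt d$. By (1),

$$
\nu(i;j_1,\dots,j_d):=e^{-\Sigma}\prod_\ell\sqrt{P^\star_{ij_\ell}}
$$

is a probability distribution on stars. Stationarity of (1) in $p$ says that a star with law $\nu$ has $dp$ frustrated half-edges on average. Hence each of its labels has law $P^\star$. For pairs, the corresponding distributions are $P^\otimes:=P^\star\otimes P^\star$ and $\nu\otimes\nu$.

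We show here that $P^\otimes$ maximizes $U$ among balanced distributions. We begin with the limiting problem. Set

$$
\begin{aligned}
I(q)&:=\log2-H(a,b),\\
\psi(q)&:=\max_x\Big(-\frac{x^2}2+\frac{1+q}2\log\Phi_q(x-h_\star,\,x-h_\star)\Big),\\
\Gamma(q)&:=2\log2-I(q)+\psi(q)+\psi(-q).
\end{aligned}
$$

Note that $\Gamma(0)=2s(h_\star)=0$.

**Lemma IX.1.** *We have $\Gamma(q)\le-0.009\,q^2$ for $|q|\le0.8$, and $\Gamma(q)<0$ for $0.8\le|q|<1$.*

The proof is in the Appendix.

**Lemma IX.2.** *For each large $d$ there is $c>0$ such that every balanced $P$ satisfies*

$$
U(P)\le2\Sigma-c\,\|P-P^\otimes\|^2.
$$

**Proof.** Let $\varepsilon=10^{-6}$.

*Step 1: The case $\min(a,b)\le\varepsilon$.* Changing the sign of the second map exchanges $a$ and $b$, so we may assume that $b\le\varepsilon$.

If $i^1=i^2$, drop the constraint on the second coordinate and use

$$
\sum_{j^2}\sqrt{P(j|i)\alpha_j}\le\sqrt{P(j^1|i)/2}.
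$$

Comparison with (1) gives $W_i\le e^\Sigma/2$.

If $i^1\ne i^2$, then adding the two constraints shows that every element of $\mathcal S_i$ satisfies

$$
\sum_\ell\eta\, i^1\,\frac{j_\ell^1-j_\ell^2}2\ \ge\ m:=d-2k\ \ge\ \frac{\sqrt d}3.
$$

Under $\alpha^{\otimes d}$ the summands are independent. Each takes the values $\pm1$ with probability $b/2$ apiece, and is otherwise zero.

- If $b\le1/d$, the event has probability at most $(db)^m/m!\le d^2b^2/m!$.
- If $b>1/d$, the sixth moment of the sum is at most $db+15(db)^2+15(db)^3\le31(db)^3$. The event then has probability at most $31\cdot3^6b^3$.

For large $d$, both bounds are at most $(b/(2e))^2$. By (6), $W_i\le b/(2e)$. Therefore

$$
U(P)\le\log2+b\log\frac eb+a(\Sigma-\log2)+b\log\frac b{2e}=a\Sigma\le\Sigma .
$$

*Step 2: The maximum of $G_2$.* For fixed $q$, the function $G_2(q,X)+\frac12\|X\|^2$ is concave in $X$. Thus $G_2(q,\cdot)$ has a unique maximizer $X(q)$, which is smooth in $q$ by the implicit function theorem.

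The symmetries $i\mapsto-i$ and $(i^1,i^2)\mapsto(i^2,i^1)$ preserve $G_2$. They conjugate $X$ by $\mathrm{diag}(-1,-1,1)$ and $\mathrm{diag}(1,-1,1)$, respectively. Hence $X(q)$ is diagonal.

For diagonal $X$, both $\mu_i^1$ and $\mu_i^2$ equal $X_{11}$ if $i^1=i^2$, and both equal $X_{22}$ otherwise. It follows that $G_2(q,X(q))=\Gamma(q)$, that $X(0)=\mathrm{diag}(x_\star,x_\star,0)$, and that

$$
G_2(q,X)\le\Gamma(q)-\tfrac12\|X-X(q)\|^2.
$$

By Lemma IX.1, $G_2$ is negative except at $(0,X(0))$. At that point it vanishes and has a negative definite Hessian.

*Step 3: An exact critical point.* We have $U(P^\otimes)=2\Sigma$. The coordinates of $P^\otimes$ are

$$
q=0,\qquad X=\mathrm{diag}\big(x_d,\ x_d,\ 2\eta x_d^2/\sqrt d\big),
$$

and they converge to $(0,X(0))$.

Consider a first-order variation of $P$ at $P^\otimes$. Since $\alpha$ is uniform and the $W_i$ are equal, both $\delta H(\alpha)$ and $\sum_i\delta\alpha_i\log W_i$ vanish. The labels of a star with law $\nu\otimes\nu$ have law $P^\otimes$. Hence

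$$
\sum_i\alpha_i\,\delta\log W_i=\frac d2\sum_{i,j}P^\otimes_{ij}\Big(\frac{\delta P(j|i)}{P^\otimes(j|i)}+\frac{\delta\alpha_j}{\alpha_j}\Big)=0 .
$$

So $P^\otimes$ is a critical point of $U_d$.

*Step 4: Conclusion.* By Step 1 and (7), $U\le\Sigma$ outside a compact set of coordinates $(q,X)$ that does not depend on $d$. Choose a closed ball about $(0,X(0))$ on which the Hessian of $G_2$ is negative definite.

By Lemma VI.2, for large $d$ the Hessian of $U_d$ is negative definite on this ball, and $U_d<0$ on the rest of the compact set. Step 3 gives the required inequality inside the ball. Outside the ball it follows from $U\le\Sigma<2\Sigma$, after decreasing $c$. ∎

## X. A proof of Proposition V.3 (Part II)

Choose a type $N=dnP^\star+O(1)$ with row sums $d\lceil n/2\rceil$ and $d\lfloor n/2\rfloor$. These two numbers have the same parity, so the off-diagonal entry can be chosen to make the diagonal even. Then $Z:=Z_N$ counts only $k$-stable bisections.

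Let $Y_\ell$ be the number of cycles of length $\ell$ in the pairing. The $Y_\ell$ converge jointly to independent Poisson variables with means $\lambda_\ell=(d-1)^\ell/(2\ell)$ [3]. We use the following form of small subgraph conditioning, in which $(Y)_m$ is a falling factorial.

**Theorem X.1 (Janson [7]).** *Suppose that there are numbers $\delta_\ell>-1$ such that*

$$
\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\to\exp\Big(\sum_{\ell\ge1}\lambda_\ell\delta_\ell^2\Big)<\infty, \tag{12}
$$

*and such that, for every finite sequence of non-negative integers $(m_\ell)$,*

$$
\frac{\mathbb E\big[Z\prod_\ell(Y_\ell)_{m_\ell}\big]}{\mathbb EZ}\to\prod_\ell\big(\lambda_\ell(1+\delta_\ell)\big)^{m_\ell}. \tag{13}
$$

*Then $Z/\mathbb EZ$ converges in distribution to an almost surely positive random variable.*

We will establish (12) and (13), and show that $\mathbb EZ=\Theta(e^{n\Sigma}/n)$. Proposition V.3 then follows.

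### A. The correlation operator

On $L^2(P^\star)$, let $J$ be the reversal $Jf(i,j)=f(j,i)$. Let $T$ be the Markov operator defined by

$$
\langle f,Tg\rangle=\mathbb E_\nu[f(i,j_1)\,g(i,j_2)].
$$

Both operators are self-adjoint and preserve the space $\mathcal H$ of mean-zero functions. Let $B$ be the restriction of $JT$ to $\mathcal H$, and set $\delta_\ell:=\operatorname{tr}B^\ell$.

**Lemma X.2.** *For large $d$, every eigenvalue $z$ of $B$ satisfies $(d-1)|z|^2<1$.*

**Proof.** Let $\chi$ be the frustration indicator of a label. The functions $i$, $i(\chi-p)$ and $\chi-p$ form an orthogonal basis of $\mathcal H$. In this basis $T=\mathrm{diag}(1,t,t)$, where $t$ is the correlation under $\nu$ between the indicators $\chi_1,\chi_2$ of two half-edges.

The operator $J$ fixes $\chi-p$. On the span of the other two functions it is a reflection, with diagonal entries $\eta(1-2p)$ and $-\eta(1-2p)$. So the eigenvalues of $B$ are $t$ and the two roots of

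$$
z^2-\eta(1-2p)(1-t)z-t=0.
$$

Under $\nu$, the sum $\sum_\ell\chi_\ell$ is a binomial variable conditioned to be at most $k$. As $d\to\infty$, the variable $(d-2\sum_\ell\chi_\ell)/\sqrt d$ converges, with its moments, to an $N(x_\star,1)$ variable conditioned to exceed $h_\star$. By (2), the limit has variance $1-x_\star(x_\star+u)$. Since

$$
\operatorname{Var}\sum_\ell\chi_\ell=dp(1-p)\big(1+(d-1)t\big),
$$

we get $dt\to-x_\star(x_\star+u)$. Thus the half-edges of a star are negatively correlated.

Also $\sqrt d(1-2p)\to2x_\star$. The eigenvalues of $\sqrt d\,B$ therefore converge to $0$ and $\eta x_\star\pm\mathrm i\sqrt{ux_\star}$. By (3), $x_\star^2+ux_\star<0.58$. ∎

### B. Establishing (12)

We use the local limit theorem in the following form [13]. Consider a sum of $n$ independent copies of a finitely supported lattice vector, within its affine span. Its point probabilities equal $1+o(1)$ times the corresponding Gaussian density times the covolume of the lattice generated by differences of support points. This holds uniformly over points of the appropriate coset at distance $O(n^{3/5})$ from the mean.

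Let $m_s(N)$ be the probability that $n$ independent stars with law $\nu$ have label counts $N$. Primes will denote the corresponding objects for pairs. Applying (4) with $P^\star$ and with $P^\otimes$ gives

$$
\mathbb EZ=e^{n\Sigma}\,\frac{m_s(N)m_e(N)}{m_h(N)},\qquad
\mathbb EZ_{N'}=e^{2n\Sigma}\,\frac{m'_s(N')m'_e(N')}{m'_h(N')}. \tag{14}
$$

Moreover $Z^2=\sum_{N'}Z_{N'}$, where $N'$ runs over the pair types with both marginals equal to $N$.

Write label counts as $dnP^\star(1+\xi/\sqrt{dn})$ with $\xi\in\mathcal H$. The covariance operator of $\xi$ is $\mathrm{Id}$ under $m_h$, is $\mathrm{Id}+J$ under $m_e$, and is $C:=\mathrm{Id}+(d-1)T$ under $m_s$. The same statements hold for pairs, with $J\otimes J$ and $T\otimes T$.

In a star with $d-1$ unfrustrated half-edges, the last entry is arbitrary. It follows that differences of star counts generate all integer arrays with total zero and row sums divisible by $d$. These form a sublattice of index $d^{|\Omega|-1}$ in the integer arrays with total zero. In particular, the star covariance operators are nonsingular.

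The local limit theorem now gives

$$
\mathbb EZ\sim e^{n\Sigma}\,d\,(\det C)^{-1/2}\,m_e(N)=\Theta(e^{n\Sigma}/n). \tag{15}
$$

Next we localize the second moment. The function $U$ is upper semicontinuous because $W_i\le1$, and it is smooth near $P^\otimes$. The marginals of $N'/(dn)$ are $P^\star+O(1/n)$. Lemma IX.2 therefore applies to $N'/(dn)$ near $P^\otimes$ with an error $O(1/n)$, and away from $P^\otimes$ by compactness. By (5), for some $c>0$ and all large $n$,

$$
\mathbb EZ_{N'}\le n^{O(1)}\exp\big(2n\Sigma-c\,\|N'-dnP^\otimes\|^2/n\big). \tag{16}
$$

So we may restrict attention to the window $\|N'-dnP^\otimes\|\le n^{3/5}$.

The mean-zero functions for pairs split as

$$
(\mathcal H\otimes1)\oplus(1\otimes\mathcal H)\oplus(\mathcal H\otimes\mathcal H),
$$

and the covariance operators respect this splitting. The first two components of the normalized deviation of $N'$ are $O(n^{-1/2})$. The third component $\zeta$ lies in the subspace $\mathcal V\subseteq\mathcal H\otimes\mathcal H$ fixed by $J\otimes J$. Put $D:=\mathrm{Id}+(d-1)T\otimes T$ on $\mathcal H\otimes\mathcal H$. From (14) and (15), uniformly in the window,

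$$
\frac{\mathbb EZ_{N'}}{(\mathbb EZ)^2}\sim d\cdot\frac{m'_e(N')}{m_e(N)^2}\cdot\frac{\exp\big(-\frac12\langle\zeta,(D^{-1}-\mathrm{Id})\zeta\rangle\big)}{\sqrt{\det D}}. \tag{17}
$$

The middle factor is the conditional law of the pair counts under $m_e'$, given that both marginals equal $N$. In the variable $\zeta$, it is supported on a translate of a full-rank lattice in $\mathcal V$ with mesh $O(n^{-1/2})$. It gives the window mass $1-o(1)$, and there it is asymptotically proportional to $e^{-\|\zeta\|^2/4}$.

Only counts with row sums divisible by $d$ are types. Given the marginals, this is a single congruence, on the row of the color $(+,+)$. Replacing an edge colored $\{(+,+),(-,-)\}$ by one colored $\{(+,-),(-,+)\}$ preserves both marginals and changes that row sum by one. So the congruence selects a coset of a sublattice of index $d$, which cancels the factor $d$ in (17).

Comparing (16) with (17) at points where $\|\zeta\|$ has order $n^{1/10}$ shows that the quadratic form of $D^{-1}-\frac12\mathrm{Id}$ is positive definite on $\mathcal V$. The sum of (17) over the window is therefore a convergent Gaussian Riemann sum. With $\zeta$ a centered Gaussian vector of covariance $\mathrm{Id}+J\otimes J$, we obtain

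$$
\begin{aligned}
\lim_{n\to\infty}\frac{\mathbb EZ^2}{(\mathbb EZ)^2}
&=(\det D)^{-1/2}\ \mathbb E\,e^{-\frac12\langle\zeta,(D^{-1}-\mathrm{Id})\zeta\rangle}\\
&=\det\big(D+(\mathrm{Id}+J\otimes J)(\mathrm{Id}-D)\big)^{-1/2}\\
&=\det\big(\mathrm{Id}-(d-1)B\otimes B\big)^{-1/2}.
\end{aligned}
$$

By Lemma X.2, the logarithm of the last expression is the convergent series $\sum_\ell\frac{(d-1)^\ell}{2\ell}(\operatorname{tr}B^\ell)^2$. This proves (12).

### C. Establishing (13)

The law of the pairing weighted by $Z/\mathbb EZ$ can be sampled in two steps. First choose uniformly an assignment of stars with counts $N$. Then choose uniformly a compatible pairing.

The first step produces $n$ independent stars with law $\nu$, conditioned on an event of probability $m_s(N)\ge n^{-O(1)}$. By Hoeffding's inequality, their empirical distribution converges to $\nu$ in probability.

Consider rooted oriented cycles of length $\ell$ that enter their $r$-th vertex through a half-edge with label $a_r$ and leave it through one with label $b_r$. The label $a_{r+1}$ must be the reversal of $b_r$, with indices taken cyclically. The expected number of such cycles is asymptotic to

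$$
\prod_{r=1}^\ell\frac{n\,d(d-1)\,P^\star(a_r)\,T(a_r,b_r)}{dn\,P^\star(b_r)}=(d-1)^\ell\prod_{r=1}^\ell T(a_r,b_r).
$$

Summing $\prod_rT(a_r,b_r)$ over the labels gives the trace of $(TJ)^\ell$ on $L^2(P^\star)$, which is $1+\delta_\ell$. After division by $2\ell$, the expected number of $\ell$-cycles tends to $\lambda_\ell(1+\delta_\ell)$. Since $k\ge2$, the monochromatic labeling contributes a positive term, so $\delta_\ell>-1$.

For tuples of vertex-disjoint cycles the same computation factorizes. If distinct cycles in a tuple overlap, their union has more edges than vertices, and such tuples contribute $O(1/n)$. This proves (13) and completes the proof of Proposition V.3. ∎

## Appendix: A proof of Lemma IX.1

Since $\Gamma$ is even, let $q=\sin\theta$ with $0\le\theta<\pi/2$. Put

$$
\kappa:=x_\star^2,\qquad \Phi_\star:=\Phi(u),\qquad \tau:=\sqrt{b/a},\qquad R_\pm:=\Phi_{\pm q}(u,u)/\Phi_\star^2.
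$$

We use the bounds (3) throughout.

Plackett's identity [11] states that $\partial_q\Phi_q$ is the bivariate normal density. It gives

$$
R_\pm=1\pm\kappa\int_0^\theta g(\pm t)\,dt,\qquad g(t):=\exp\Big(\frac{u^2\sin t}{1+\sin t}\Big).
$$

For $0\le t<\pi/2$,

$$
1\le g(t)\le1+\frac{0.08\sin t}{1+\sin t}\le1.04,\qquad 1-\frac{0.08\sin t}{1-\sin t}\le g(-t)\le1. \tag{18}
$$

The concave function $v\mapsto\frac{1\pm q}2\log\Phi_{\pm q}(v,v)$ has slope $x_\star w_\pm$ at $v=u$, where

$$
w_\pm:=\frac{(1\pm q)\,\Phi(u\tau^{\pm1})}{\Phi_\star R_\pm}.
$$

Bounding it by its tangent in the definition of $\psi$, and using (2), we get

$$
\Gamma(q)\le-I(q)+a\log R_++b\log R_-+\frac\kappa2\big((w_+-1)^2+(w_--1)^2\big). \tag{19}
$$

### A. The range $0\le q\le0.8$

On this range,

$$
q(1+\theta^2/6)\le\theta\le q+q^3/4\le1.16\,q,\qquad 1-\cos\theta\le q/2.
$$

The function $\sin t/(1+\sin t)$ is increasing, and $\sin t/(1-\sin t)$ is convex. Hence (18) gives

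$$
R_+\le1+\kappa\theta+\frac{0.08\kappa q\theta}{1+q},\qquad R_-\le1-\kappa\theta+\frac{0.04\kappa q\theta}{1-q}.
$$

With $y=\kappa\theta<0.369$, we also have

$$
\begin{aligned}
a\log(1+y)+b\log(1-y)&=q\operatorname{artanh}y+\tfrac12\log(1-y^2)\\
&\le q\theta\Big(\kappa-\frac{\kappa^2}2+\theta^2\Big(\frac{\kappa^3}{3(1-y^2)}-\frac{\kappa^2}{12}\Big)\Big)\le0.328\,q\theta .
\end{aligned}
$$

By concavity of the logarithm,

$$
a\log R_++b\log R_-\le q\theta\Big(0.328+0.04\kappa+\frac{0.02\kappa}{1-y}\Big)\le0.357\Big(q^2+\frac{q^4}4\Big). \tag{20}
$$

For $0\le z=\sin t\le0.8$, (18) gives

$$
g(-t)\ge1-0.08z-0.4z^2\ge0.975(1-z^2/2)\ge0.975\cos t.
$$

Therefore

$$
1+0.395q\le R_+\le1+0.48q,\qquad 1-0.47q\le R_-\le1-0.385q. \tag{21}
$$

We next bound $w_+$. Note that $(1+q)(1-\tau)=1+q-\cos\theta\in[q,3q/2]$. On $[0,\infty)$ the function $\Phi$ is concave, with slope at most $0.4$. It follows that

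$$
1+0.72q\le w_+R_+\le1+0.826q.
$$

For $w_-$, note that $(1-q)(\tau^{-1}-1)=q-1+\cos\theta\in[q/2,q]$ and that $\tau^{-1}\le3$. Also $\Phi(3u)>0.797>1.3\Phi_\star$. The chord of $\Phi$ over $[u,3u]$ and its tangent at $u$ give

$$
1-0.925q\le w_-R_-\le1-0.824q.
$$

Together with (21), these bounds yield

$$
0\le w_+-1\le\frac{0.431q}{1+0.395q},\qquad 0\le1-w_-\le\frac{0.54q}{1-0.385q}.
$$

The last term of (19) is thus at most

$$
0.1985\,q^2\Big(\frac{0.431^2}{(1+0.395q)^2}+\frac{0.54^2}{(1-0.385q)^2}\Big)\le q^2(0.095+0.06q). \tag{22}
$$

The bracket is convex, so this inequality only needs checking at $q=0$ and $q=0.8$, after division by $q^2$.

Finally, $I(q)\ge q^2/2+q^4/12+q^6/30$. Substituting (20) and (22) into (19) gives

$$
\Gamma(q)\le-q^2\big(0.048-0.06q-0.006q^2+q^4/30\big).
$$

The bracket decreases on $[0,0.8]$ and exceeds $0.009$ at $q=0.8$. This proves the first assertion.

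### B. The range $0.8\le q<1$

Here $0<b\le0.1$. By (2), we can rewrite (19) as

$$
\Gamma(q)\le H(a,b)+\log(\Phi_\star R_+)-b\log\frac{R_+}{R_-}+\frac\kappa2(w_+-1)^2+\frac\kappa2\big((1-w_-)^2-1\big). \tag{23}
$$

Put $r=\sqrt b$. We bound the five terms in order.

1. We have $H(a,b)\le b\log(1/b)+b$.

2. At $\theta=\pi/2$ we have $\Phi_\star R_+=1$. Also $\pi/2-\theta=2\arcsin r\in[2r,2.04r]$, and $1.03\le g\le1.04$ on $[\theta,\pi/2]$. Hence
$$
1-0.52r\le\Phi_\star R_+\le1-0.49r.
$$
The second term is at most $-0.49r-0.12b$.

3. We have $R_+\ge1+\kappa\theta\ge1.366$. By monotonicity and (21) at $q=0.8$, we have $R_-\le0.692$. The third term is at most $-0.67b$.

4. Since $1-b\le2a\Phi(u\tau)\le1-b+0.23r$, the bounds in item 2 give $0\le w_+-1\le0.75r$. The fourth term is at most $0.12b$.

5. We have $\tau^{-1}\ge3$ and $0.58<(2\Phi_\star-1)/\Phi_\star^2\le R_-\le0.692$. Hence $3.75b\le w_-\le1$. The fifth term is at most $-1.48b+2.8b^2\le-1.2b$.

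Adding these bounds in (23), we obtain

$$
\Gamma(q)\le r\big(r(-2\log r-0.87)-0.49\big).
$$

The maximum of $r(-2\log r-0.87)$ over $r>0$ is $2e^{-1.435}<0.48$. Hence $\Gamma(q)<0$. ∎
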